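\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\oB}{\overline{B}}
\newcommand{\BG}{B\overline{\Gamma}{}^{\omega}_{2n}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[The Mather--Thurston theorem for symplectomorphisms]{Manifold calculus and the Mather--Thurston theorem for symplectomorphisms}
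\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mather--Thurston theorem identifies the homology of the classifying space for foliated products with the homology of a space of sections. It is known for three of the four classical geometries: smooth, volume preserving and contact. We prove it for the fourth, that is, for the symplectomorphisms and the Hamiltonian diffeomorphisms of an arbitrary symplectic manifold. The proof shows that the two sides have the same tower of homotopy sheafifications and that both towers converge. As a consequence, the homotopy group in degree $2n+1$ of Haefliger's space for framed symplectic foliations of codimension $2n$ is $\RR$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a symplectic manifold of dimension $2n\geq 2$, without boundary, and let $\Symp_c(M)$ be its group of compactly supported symplectomorphisms. For a topological group $G$ with underlying discrete group $G^\delta$, write $\oB G$ for the homotopy fibre of $BG^\delta\to BG$. The space $\oB\Symp_c(M)$ classifies flat symplectic connections on trivial $M$-bundles. Such a connection has a germ at each point of $M$, and this defines a map
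\begin{equation}\label{MT}
\oB\Symp_c(M)\longrightarrow \Gamma_c(M;E^s)
\end{equation}
to the space of compactly supported sections of a bundle $E^s$ over $M$. The fibre of $E^s$ is Haefliger's classifying space $\BG$ for transversely symplectic foliations of codimension $2n$ with framed normal bundle.

For the group of all diffeomorphisms, the analogue of (\ref{MT}) is a homology isomorphism. This is the theorem of Mather and Thurston \cite{Thurston, Mather}; other proofs are due to Segal and McDuff \cite{Segal, McDuff80} and to Meigniez \cite{Meigniez}. McDuff \cite{McDuffVol} proved the volume preserving version, which is the case $n=1$ of our problem. Nariman \cite{Nariman} proved the contact and piecewise linear versions, and records the expectation that a theorem of this kind should hold for transverse structures with a fragmentation property. Hamiltonian diffeomorphisms have been known to have that property since 1978, when Banyaga \cite{Banyaga} used it to compute the first homology group of the source of (\ref{MT}). To our knowledge, the symplectic Mather--Thurston theorem has nevertheless remained open for every $n\geq 2$, even for $M=\RR^{2n}$.

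The difficulty is symplectic rigidity. The axioms of \cite{Nariman}, for instance, require one to know beforehand that every embedding of open discs induces a homology isomorphism. Symplectic discs come in many inequivalent shapes, and a large one cannot be squeezed into a small one, so this is already a substantial part of what has to be proved.

We avoid the issue by using manifold calculus \cite{Weiss} in the form given to it by Boavida de Brito and Weiss \cite{BW}. They call a cover a \emph{$k$-cover} if any $k$ points lie in a single member, and they show that the $k$th Taylor approximation of a presheaf is its homotopy sheafification for $k$-covers. Sheafification makes sense without isotopy invariance, and it only sees germs along finite sets. By Darboux's theorem, these germs carry no symplectic invariants. What remains is to show that the tower of sheafifications converges. Our main result is

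\begin{thm}\label{main}
For every symplectic manifold $M$, the map \textup{(\ref{MT})} is an integral homology isomorphism onto the path component which contains its image.
\end{thm}

We deduce it from a Hamiltonian version. The transverse symplectic form defines a map $\BG\to K(\RR,2)$, whose homotopy fibre we call $Y^h$. In section \ref{flat} we define a bundle $E^h$ over $M$ with fibre $Y^h$, and a space $X^h_c(M)$ of flat Hamiltonian connections. For connected $M$, the latter is $\oB\Ham_c(M)$ if $M$ is non-compact and $\oB\Ham(M)\times K(\RR,1)$ if $M$ is closed.

\begin{thm}\label{mainham}
The space $Y^h$ is $2n$-connected, and for every symplectic manifold $M$ the map
\[
X^h_c(M)\longrightarrow\Gamma_c(M;E^h)
\]
is an integral homology isomorphism.
\end{thm}

These theorems have the following consequences, proved in sections \ref{haefliger} and \ref{groups}.
\begin{enumerate}
\item The Calabi invariant gives an isomorphism $\pi_{2n+1}(\BG)\cong\RR$. On a complex of dimension at most $2n+2$, a real cohomology class $u$ of degree two comes from a framed symplectic Haefliger structure if and only if $u^{n+1}=0$.
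\item For every star-shaped open set $U\subset\RR^{2n}$, the inclusion of discrete groups $\Symp_c(U)^\delta\to\Symp_c(\RR^{2n})^\delta$ is a homology isomorphism.
\item For closed $M$, the homology of $\oB\Symp(M)$ depends only on the homotopy type of $M$, the symplectic vector bundle $TM$ and the class $[\omega]$.
\item A bundle of closed symplectic manifolds which is formally flat is bordant to a flat bundle.
\end{enumerate}

Several ingredients of the proof come from elsewhere. Bott and Segal \cite{BottSegal} used multi-local covers to compare Gelfand--Fuks cohomology with the cohomology of a section space, which is the Lie algebra counterpart of our strategy. The convergence of the tower for section spaces is classical \cite{Anderson, Arone}; we include a proof. The homotopy in Lemma \ref{frag} is Thurston's fragmentation homotopy \cite{Mather}, corrected by Moser's method \cite{Moser}.

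\subsection*{Outline of the paper}
Section \ref{flat} sets up flat connections and the Moser correction. Section \ref{tower} gives a model for the Taylor tower built from finite homotopy limits; it involves no symplectic geometry. In section \ref{convergence} we prove that the tower converges for flat Hamiltonian connections. Theorems \ref{mainham} and \ref{main} follow in sections \ref{ham} and \ref{symp}, and the last two sections contain the applications. The appendix collects the facts about subdivision that we use.

\subsection*{Spaces, families and notation}
Spaces are simplicial sets, $C_*$ denotes integral chains, and $\RR$ is discrete when it is used as a coefficient group. A chain complex is \emph{$r$-connective} if its homology vanishes in all degrees less than $r$.

Families are parametrised by compact convex polytopes $B$. A presheaf $X$ on the category of polytopes and smooth maps determines the space $X(\Delta^\bullet)$, which we also call $X$. The \emph{stalk} of $X$ at $b\in B$ is the colimit of the $X(B_0)$ over the polytopes $B_0\subset B$ which are neighbourhoods of $b$ in $B$. For a manifold $V$, the presheaf of smooth maps to $V$ is written $\Sing V$; it has the homotopy type of $V$. We write $\cA^q$ and $\cZ^q$ for the presheaves of $q$-forms and of closed $q$-forms. The space $\cA^q$ is contractible, $d\colon\cA^q\to\cZ^{q+1}$ is a Kan fibration, and $\cZ^q$ is a $K(\RR,q)$; see \cite{Sullivan}.

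The \emph{fibres} of $B\times V$ are the submanifolds $\{t\}\times V$, and $\omega$ also denotes the pullback of the symplectic form to $B\times M$. We fix a complete Riemannian metric on $M$ and write $V^\epsilon$ for the open $\epsilon$-neighbourhood of a subset $V$.

\section{Flat connections}\label{flat}

\begin{defn}
Let $V\subset M$ be open and let $B$ be a polytope. A \emph{flat symplectic connection} on $B\times V$ is a closed $2$-form $\tau$ which restricts to $\omega$ on every fibre and satisfies $\tau^{n+1}=0$. A \emph{flat Hamiltonian connection} is a $1$-form $\eta$ which restricts to zero on every fibre and satisfies $(\omega+d\eta)^{n+1}=0$.

These form presheaves $X^s(V)$ and $X^h(V)$ in the variable $B$. The connections $\tau=\omega$ and $\eta=0$ are called \emph{trivial}.
\end{defn}

We omit the superscript in statements which apply to both cases. For an open set $O\subset M$, let $X(V,O)\subset X(V)$ consist of the connections which are trivial over $V\cap O$. Let $X_c(M)$ be the union of the $X(M,O)$ with $M\setminus O$ compact. Each of these spaces has a single vertex.

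\begin{rem}\label{models}
The kernel of $\tau$ is a foliation transverse to the fibres, with symplectic holonomy, and every such foliation comes from a unique $\tau$. Taking holonomy identifies $X^s_c(M)$ with $\cG/\Symp_c(M)^\delta$, where $\cG$ is the simplicial group of smooth families of symplectomorphisms with support in a common compact set. This is the usual model for $\oB\Symp_c(M)$.

If we write $\eta=-\sum H_i\,dt_i$, the condition on $\eta$ is the Maurer--Cartan equation for the functions $H_i$ under the Poisson bracket. Suppose that $M$ is connected. The Poisson algebra $C^\infty_c(M)$ is the Lie algebra of $\Ham_c(M)$ if $M$ is non-compact, and is the product of that Lie algebra with $\RR$ if $M$ is closed. This gives the description of $X^h_c(M)$ in the introduction.
\end{rem}

\subsection{Formal connections}
Let $E(B)$ be the set of pairs consisting of a smooth map $x\colon B\to M$ and a germ, along the graph of $x$, of a flat connection on $B\times M$. There is a projection $E\to\Sing M$, and the trivial connection gives a section of it, the \emph{zero section}. Let $Y$ be the fibre over the origin when $M=\RR^{2n}$. The space $Y^s$ is the usual model for $\BG$; compare the introduction of \cite{Nariman}.

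\begin{prop}\label{bundle}
The map $E\to\Sing M$ is a simplicial fibre bundle with fibre $Y$. Moreover, the square
\begin{equation}\label{localsquare}
\begin{CD}
E^h @>>> \cA^1\\
@VVV @VV{d}V\\
E^s @>>> \cZ^2
\end{CD}
\end{equation}
is cartesian, and hence homotopy cartesian. Here the left map is $\eta\mapsto\omega+d\eta$, and the horizontal maps restrict $\eta$ and $\tau-\omega$ to the graph of $x$.
\end{prop}

\begin{proof}
Fix $x\colon B\to M$. By Darboux's theorem with parameters, there is a fibrewise symplectic diffeomorphism $\varphi$ from a neighbourhood of $B\times 0$ in $B\times\RR^{2n}$ to a neighbourhood of the graph of $x$, taking $B\times 0$ to the graph.

Let $\kappa$ be a germ along $B\times 0$ of a closed $2$-form which vanishes on fibres, and let $a$ be a primitive of $\kappa|_{B\times 0}$. Then $\kappa$ has exactly one primitive which vanishes on fibres and restricts to $a$. Indeed, the homotopy operator of the radial contraction of $\RR^{2n}$ produces one, and a closed $1$-form which vanishes on fibres is pulled back from $B$. This shows that the square is cartesian.

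It also shows that $\varphi^*\omega=\omega_{\mathrm{std}}+d\gamma$ for some $\gamma$ which vanishes on fibres. For $B=\Delta^p$, the maps $\tau\mapsto\varphi^*\tau$ and $\eta\mapsto\varphi^*\eta+\gamma$ trivialise $E^s$ and $E^h$ over the simplex $x$.
\end{proof}

In particular, $Y^h$ is the homotopy fibre of $Y^s\to K(\RR,2)$.

Replace $E\to\Sing M$ functorially by a Kan fibration. By the proposition, this does not change the homotopy type of the fibres. Let $\Gamma(V,O;E)$ be the space of its sections over $\Sing V$ which agree with the zero section over $\Sing(V\cap O)$. Let $\Gamma_c(M;E)$ be the union of the $\Gamma(M,O;E)$ with $M\setminus O$ compact. Passing to germs is a map $X(V)\times\Sing V\to E$, and its adjoint
\begin{equation}\label{germmap}
X(V,O)\longrightarrow\Gamma(V,O;E)
\end{equation}
is natural in $V$ and $O$. This defines the maps in Theorems \ref{main} and \ref{mainham}.

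\subsection{The Moser correction}
We shall pull back Hamiltonian connections along maps of the form $(t,x)\mapsto(\rho(t,x),x)$. Such a map preserves $\omega$, so the pullback still satisfies $(\omega+d\eta)^{n+1}=0$. However, it need not vanish on fibres. The following construction repairs this.

Let $\eta$ be a $1$-form on $B\times M$. Let $v=(v_s)_{s\in[0,1]}$ be a time-dependent vector field on $B\times M$, compactly supported and tangent to the fibres, with flow $\psi_s$. Put
\[
\eta^v=\psi_1^*\eta+\int_0^1\psi_s^*(\iota_{v_s}\omega)\,ds.
\]
By Cartan's formula,
\begin{equation}\label{gauge}
\omega+d\eta^v=\psi_1^*(\omega+d\eta).
\end{equation}

\begin{defn}
Let $\eta$ be a compactly supported $1$-form on $B\times M$ with $(\omega+d\eta)^{n+1}=0$, and let $\beta_t$ be its restriction to the fibre over $t$. We call $\eta$ \emph{admissible} if $\omega+s\,d\beta_t$ is non-degenerate for all $s\in[0,1]$ and $t\in B$. In that case define $v$ on the fibre over $t$ by
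\[
\iota_{v_s}(\omega+s\,d\beta_t)=-\beta_t,
\]
and put $R(\eta)=\eta^v$. We call $\eta$ \emph{$\epsilon$-admissible} if, in addition, $|v_s|<\epsilon$ everywhere.
\end{defn}

For forms $\eta$ with $(\omega+d\eta)^{n+1}=0$ and with support in a given compact subset of $M$, $\epsilon$-admissibility holds as soon as the $\beta_t$ are sufficiently $C^1$-small.

\begin{lem}\label{moser}
If $\eta$ is admissible, then $R(\eta)$ is a compactly supported flat Hamiltonian connection. The operator $R$ has the following properties, where $V\subset M$ is open.
\begin{enumerate}
\item It commutes with pullback along smooth maps $B'\to B$.
\item If all the $\beta_t$ vanish on $V$, then $R(\eta)=\eta$ on $B\times V$.
\item Among $\epsilon$-admissible forms, the restriction of $R(\eta)$ to $B\times V$ depends only on the restriction of $\eta$ to $B\times V^\epsilon$.
\item If $\eta$ is $\epsilon$-admissible and its restriction to $B\times V^\epsilon$ is pulled back from $V^\epsilon$, then $R(\eta)=0$ on $B\times V$.
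\end{enumerate}
\end{lem}

\begin{proof}
The equation $(\omega+dR(\eta))^{n+1}=0$ follows from (\ref{gauge}). Now work on a single fibre and write $\beta=\beta_t$. The definition of $v$ gives $\iota_{v_s}\beta=0$, so
\[
\psi_1^*\beta=\int_0^1\frac{d}{ds}\,\psi_s^*(s\beta)\,ds
=\int_0^1\psi_s^*\bigl(\beta+s\,\iota_{v_s}d\beta\bigr)\,ds
=-\int_0^1\psi_s^*(\iota_{v_s}\omega)\,ds.
\]
Thus $R(\eta)$ vanishes on fibres.

Property (1) holds because $v$ is defined fibre by fibre, and (2) holds because in that case $v=0$ on $B\times V$. For (3), note that trajectories which start in $V$ stay in $V^\epsilon$. In (4) these trajectories are moreover independent of $t$. So $R(\eta)|_{B\times V}$ is pulled back from $V$, and since it vanishes on fibres it is zero.
\end{proof}

As a first application, connections can be extended, locally in the parameter.

\begin{prop}\label{soft}
Let $\eta\in X^h(V,O)(B)$, let $W\subset V$ be compact, and let $b\in B$. Then there are a neighbourhood $B_0$ of $b$ and a compactly supported element of $X^h(M,O)(B_0)$ which agrees with $\eta$ near $B_0\times W$.
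\end{prop}

\begin{proof}
Choose $\mu\colon M\to[0,1]$ with compact support in $V$ and equal to $1$ near $W$. Let $\eta'$ be the pullback of $\eta$ along
\[
(t,x)\mapsto\bigl(b+\mu(x)(t-b),\,x\bigr).
\]
Outside the support of $\mu$ this map factors through the fibre over $b$, so $\eta'$ vanishes there and extends by zero to $B\times M$. It agrees with $\eta$ near $B\times W$ and vanishes on $B\times O$. Its restriction to the fibre over $t$ tends to zero in the $C^1$-norm as $t\to b$. Hence $\eta'$ is admissible over some neighbourhood $B_0$ of $b$, and $R(\eta')$ is as required by Lemma \ref{moser}(2).
\end{proof}

\section{A finite model for the Taylor tower}\label{tower}

Let $N$ be a finite simplicial complex of dimension at most $2n$, with a metric, and let $N_j$ be its $j$th barycentric subdivision. In this section $F$ is a contravariant functor from the compact subsets of $N$ to chain complexes. We assume that $F$ is \emph{continuous}: for every $W$, the map $\colim F(Z)\to F(W)$ is a quasi-isomorphism, where $Z$ runs through the compact neighbourhoods of $W$ in $N$.

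\begin{defn}
Let $P_{k,j}$ be the poset of those subcomplexes of $N_j$, including the empty one, which lie in a union of at most $k$ simplices. The \emph{$k$th Taylor approximation} to $F(N)$ is
\[
T_kF=\colim_j\ \holim_{W\in P_{k,j}}F(W).
\]
\end{defn}

The transition maps are induced by the maps of posets $P_{k,j+1}\to P_{k,j}$ which send a subcomplex to its carrier, followed by restriction. There is a natural map $F(N)\to T_kF$.

We compute each homotopy limit as the total complex of normalised cochains. An $r$-cochain assigns an element of $F(W_0)$ to each strictly increasing chain $W_0\subset\dots\subset W_r$. Such a chain has $r\leq k\,2^{2n+1}$, a bound which does not depend on $j$.

\begin{rem}
The unions of at most $k$ simplices of $N_j$ form a $k$-cover of $N$ by closed sets, and the homotopy limit over $P_{k,j}$ is the \v{C}ech homotopy limit of that cover. So $T_k$ is a version of the sheafification of \cite{BW}. Since our functors are not known to be isotopy invariant, we prove directly the two properties of $T_k$ that we need.
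\end{rem}

\begin{prop}\label{local}
Let $F\to G$ be a map of continuous functors which is a quasi-isomorphism on every set of at most $k$ points. Then $T_kF\to T_kG$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $D(W)$ be one of the homology groups of the cone of $F(W)\to G(W)$. The spectral sequences of the homotopy limits have a uniformly bounded number of columns. It therefore suffices to show that every cochain on $P_{k,j}$ with coefficients in $D$ becomes zero on $P_{k,j'}$ for large $j'$.

Let $e\in D(W)$. If $S\subset W$ has at most $k$ points, then $D(S)=0$, so by continuity $e$ vanishes on a neighbourhood of $S$ in $W$. Since $W^k$ is compact, there is a $\delta>0$ such that $e$ vanishes on every compact subset of $W$ which can be covered by $k$ sets of diameter less than $\delta$. A cochain involves finitely many elements $e$. It becomes zero once the mesh of $N_{j'}$ is less than each of the corresponding numbers $\delta$.
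\end{proof}

\subsection{Cross effects}
Let $W$ be a subcomplex of $N_j$ with maximal simplices $\sigma_1,\dots,\sigma_r$. Let $W^\circ$ be obtained by deleting their interiors, and put $W_I=W^\circ\cup\bigcup_{i\in I}\sigma_i$ for $I\subset\{1,\dots,r\}$. The \emph{cross effect} $\cre_WF$ is the total homotopy fibre of the cube $I\mapsto F(W_I)$.

\begin{prop}\label{filtration}
The homotopy fibre of $F(N)\to\holim_{P_{k,j}}F$ is a finite iterated extension of cross effects $\cre_WF$, where each $W$ has more than $k$ maximal simplices.
\end{prop}

\begin{proof}
The complex $F(N)$ is the homotopy limit of $F$ over all subcomplexes of $N_j$. Starting from $P_{k,j}$, adjoin the missing subcomplexes one at a time, in an order compatible with inclusion. Each of them has more than $k$ maximal simplices. When $W$ is adjoined, the map from the new homotopy limit to the old one has the same homotopy fibre as
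\[
F(W)\longrightarrow\holim_{W'\subsetneq W}F(W').
\]
Every proper subcomplex of $W$ lies in a smallest $W_I$, and that $W_I$ is again proper. By cofinality, the homotopy fibre is $\cre_WF$.
\end{proof}

\begin{lem}\label{cross}
Let $L$ be a contravariant functor from subcomplexes of $N_j$ to spaces. Suppose that, for every $I$, the space $L(W_I)$ is the homotopy fibre product of the maps
\[
p_i\colon L(W^\circ\cup\sigma_i)\longrightarrow L(W^\circ),\qquad i\in I.
\]
\begin{enumerate}
\item If $L$ takes values in sets and the $p_i$ are surjective, then the homology of $\cre_WC_*(L)$ is concentrated in degree zero.
\item If the homotopy fibres of the $p_i$ are non-empty and connected, then $\cre_WC_*(L)$ is $r$-connective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi_i(y)$ be the homotopy fibre of $p_i$ over $y\in L(W^\circ)$. The cube $I\mapsto C_*(L(W_I))$ is the homotopy colimit, over $y$ in the space $L(W^\circ)$, of the cubes $I\mapsto\bigotimes_{i\in I}C_*(\Phi_i(y))$. Total homotopy fibres of chain complexes commute with homotopy colimits. So the cross effect is the homotopy colimit over $y$ of
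\[
\bigotimes_{i=1}^r\ker\bigl(C_*(\Phi_i(y))\to\ZZ\bigr).
\]
In case (1) this is equivalent to a direct sum of free abelian groups in degree zero. In case (2) each of the $r$ factors is $1$-connective.
\end{proof}

\section{Convergence}\label{convergence}

Fix a smooth triangulation of $M$. Let $A$ be a subcomplex containing all but finitely many simplices, and let $N$ be a finite subcomplex whose interior contains the closure of $M\setminus A$. (For closed $M$ one may take $A=\varnothing$ and $N=M$.) For compact $W\subset N$ put
\[
X_A(W)=\colim_{V\supset W,\ O\supset A}X^h(V,O),\qquad
\Gamma_A(W)=\colim_{V\supset W,\ O\supset A}\Gamma(V,O;E^h),
\]
where $V$ and $O$ are open in $M$. The functors $C_*(X_A)$ and $C_*(\Gamma_A)$ are continuous. Extension by zero identifies $X_A(N)$ with the presheaf of flat Hamiltonian connections on $M$ which vanish near $A$.

\begin{thm}\label{converges}
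The homotopy fibre of $C_*(X_A(N))\to T_kC_*(X_A)$ is $(k+1)$-connective.
\end{thm}

The proof compares this homotopy fibre with a strict kernel. In what follows, $\ZZ[X]$ is the free abelian group on a set $X$; sums of connections are always formal sums. Let $K_k(B)\subset\ZZ[X_A(N)(B)]$ consist of the elements $z$ for which there is a $\delta>0$ with the following property:
\begin{equation}\tag{$*$}
\begin{minipage}{0.8\textwidth}
$z$ restricts to zero on $B\times V$ whenever the open set $V\subset M$ is a union of at most $k$ sets of diameter less than $\delta$.
\end{minipage}
\end{equation}
This is a presheaf of abelian groups. We write $K_k(\Delta^\bullet)$ for the associated chain complex, whose differential is the alternating sum of the face maps. Theorem \ref{converges} is the combination of the next two lemmas.

\begin{lem}
The homotopy fibre in Theorem \ref{converges} is quasi-isomorphic to $K_k(\Delta^\bullet)$.
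\end{lem}

\begin{proof}
Fix $j$. For a polytope $B$, let $\Phi_j(B)$ be the homotopy fibre of
\[
\ZZ[X_A(N)(B)]\longrightarrow\holim_{W\in P_{k,j}}\ZZ[X_A(W)(B)].
\]
This is a bounded complex of presheaves in degrees $\leq 0$. Its homology in degree zero is the presheaf $K_{k,j}$ of elements which restrict to zero on every $W\in P_{k,j}$. The homotopy fibre in the theorem is the colimit over $j$ of the total complexes of $\Phi_j(\Delta^\bullet)$.

Let $L(W)$ be the stalk of $X_A(W)$ at a point $b\in B$. If two connections are defined near compact sets $W$ and $W'$ and agree near $W\cap W'$, then they glue after their domains are shrunk. Therefore
\[
L(W\cup W')=L(W)\times_{L(W\cap W')}L(W').
\]
All restriction maps of $L$ are surjective, by Proposition \ref{soft}. So Proposition \ref{filtration} and Lemma \ref{cross}(1) show that the stalk of $\Phi_j$ at $b$ has homology only in degree zero. By Lemma \ref{subdivision}(3), the inclusion of $K_{k,j}(\Delta^\bullet)$ in the total complex of $\Phi_j(\Delta^\bullet)$ is a quasi-isomorphism.

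It remains to see that $\bigcup_jK_{k,j}=K_k$. An element satisfying $(*)$ lies in $K_{k,j}$ when the mesh of $N_j$ is small enough. Conversely, let $z\in K_{k,j}(B)$, and let $Z\subset N$ be a compact set containing the supports of the connections which occur in $z$. Then $z$ vanishes near every set of at most $k$ points of $Z$. Since $Z^k$ is compact and all these connections are zero outside $Z$, condition $(*)$ follows.
\end{proof}

\begin{lem}\label{frag}
The complex $K_k(\Delta^\bullet)$ is $(k+1)$-connective.
\end{lem}

\begin{proof}
Let $z\in K_k(\Delta^i)$ be a cycle, where $i\leq k$. Choose $\delta$ as in $(*)$ and put $\epsilon=\delta/7$. Let $Z\subset M\setminus A$ be a compact set containing the supports of the connections which occur in $z$.

\smallskip
\emph{Step 1: the fragmentation map.} Choose smooth functions $\mu_1,\dots,\mu_r\geq 0$ on $M$, with supports of diameter less than $\epsilon$, whose sum is $1$ on an open neighbourhood $U$ of $Z$. Choose disjoint closed intervals $J_1,\dots,J_r\subset(0,1)$. Let $\chi_a\colon[0,1]\to[0,1]$ be smooth and non-decreasing, equal to $0$ to the left of $J_a$ and to $1$ to the right of $J_a$. For $u,t\in[0,1]$ and $x\in U$ put
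\[
\theta_u(t,x)=(1-u)\,t+u\sum_{a=1}^r\mu_a(x)\chi_a(t).
\]
This is non-decreasing in $t$, and fixes $t=0$ and $t=1$. Write $\Delta^i=\{0\leq t_1\leq\dots\leq t_i\leq 1\}$ and define
\[
\Theta\colon[0,1]\times\Delta^i\times U\to\Delta^i\times U,\qquad
\Theta(u,t,x)=\bigl(\theta_u(t_1,x),\dots,\theta_u(t_i,x),\,x\bigr).
\]
These maps, for varying $i$, commute with the face inclusions. If $\eta$ is a connection supported in $Z$, then so is the form $\Theta^*\eta$, and we extend it by zero to $M$. The $C^1$-norms of its restrictions to the fibres are at most a constant times the $C^1$-norm of $\eta$, where the constant depends only on $\Theta$ and $Z$.

\smallskip
\emph{Step 2: making the cycle small.} By Lemma \ref{subdivision}(1) we may replace $z$ by an iterated barycentric subdivision. This changes neither $\delta$ nor $Z$. It replaces each connection $\eta$ by its pullbacks along affine maps $\Delta^i\to\Delta^i$ whose derivatives tend to zero. Since $\eta$ has only $dt$-components, these pullbacks tend to zero in the $C^1$-norm. We may therefore assume that $\Theta^*\eta$ is $\epsilon$-admissible for every $\eta$ occurring in $z$.

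\smallskip
\emph{Step 3: the homotopy.} Write $z=\sum m_\eta[\eta]$ and put
\[
w=\sum m_\eta\,[R(\Theta^*\eta)].
\]
The connections $R(\Theta^*\eta)$ are supported in $Z$, by Lemma \ref{moser}(2). Let $V$ be a union of at most $k$ sets of diameter less than $\epsilon$. Then $z$ restricts to zero over $V^\epsilon$ by $(*)$, and so $w$ restricts to zero over $V$ by Lemma \ref{moser}(3). Thus $w\in K_k([0,1]\times\Delta^i)$.

Both $\Theta^*$ and $R$ commute with the face maps, so $w$ is a cycle for the presheaf $B\mapsto K_k([0,1]\times B)$. Its restriction to $u=0$ is $z$. By Lemma \ref{subdivision}(2), $z$ is homologous to the restriction $z'$ of $w$ to $u=1$.

\smallskip
\emph{Step 4: the cycle $z'$ is locally zero.} Every point of $\Delta^i$ has a neighbourhood $B_0$ on which the range of each coordinate $t_l$ meets at most one of the intervals $J_a$. Let $S$ be the union of the sets $\supp\mu_a$ over the indices $a$ which arise in this way. There are at most $i\leq k$ such indices.

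Let $\Theta_1$ be the restriction of $\Theta$ to $u=1$. On $B_0\times(U\setminus S)$ the map $\Theta_1$ is independent of $t$. So on $B_0\times(M\setminus S)$ the form $\Theta_1^*\eta$ is pulled back from $M\setminus S$. By Lemma \ref{moser}(4), the connection $R(\Theta_1^*\eta)$ vanishes over $B_0$ outside the closure of $S^\epsilon$. By Lemma \ref{moser}(3), its restriction to $B_0\times S^{2\epsilon}$ is determined by the restriction of $\eta$ to $\Delta^i\times S^{3\epsilon}$. Hence the same is true of its restriction to all of $B_0\times M$.

Now $S^{3\epsilon}$ is a union of at most $k$ sets of diameter less than $7\epsilon=\delta$, so $z$ restricts to zero over it. It follows that $z'$ restricts to zero on $B_0$. An iterated barycentric subdivision of $z'$ is therefore zero, and $z'$ is a boundary.
\end{proof}

\section{The Hamiltonian case}\label{ham}

We keep the notation of section \ref{convergence}. If $W$ is a subcomplex of some $N_j$, open regular neighbourhoods give a cofinal family of pairs $(V,O)$ for which the inclusion $(W,W\cap A)\to(V,V\cap O)$ is a homotopy equivalence of pairs. So $\Gamma_A(W)$ is a model for the space of sections of $E^h$ over $W$ which agree with the zero section over $W\cap A$.

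If $S\subset N$ is finite, then $X_A(S)$ is a product of copies of $Y^h$ indexed by $S\setminus A$. By Proposition \ref{bundle}, the map (\ref{germmap}) induces a weak equivalence
\begin{equation}\label{points}
X_A(S)\xrightarrow{\ \simeq\ }\Gamma_A(S).
\end{equation}

The first stage of the tower already gives the connectivity of $Y^h$.

\begin{prop}\label{conn}
The space $Y^h$ is $2n$-connected.
\end{prop}

\begin{proof}
Take $M=\RR^{2n}$, so that $Y^h\to E^h$ is a weak equivalence. Since $Y^h$ has one vertex, its fundamental group is generated by edges. An edge is the germ at the origin of a form $\eta=-H\,dt$ on $[0,1]\times\RR^{2n}$. Every such form is flat, for reasons of degree, so we may take $H$ to be compactly supported. Let $x(u)$ be a path from the origin to a point outside the support. The germs of $\eta$ at the points $(t,x(u))$ define an element of $E^h([0,1]^2)$. On each of the sides $t=0$ and $t=1$ it is the zero section along $x$, and on the side $u=1$ it is constant. So the edge is null-homotopic, and $Y^h$ is simply connected.

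Now let $A$ be the complement of an open $2n$-simplex. Since $M$ is contractible, we may identify $E^h$, up to fibrewise weak equivalence, with a product in which the zero section is constant at the base point $*$ of $Y^h$. Put
\[
G(W)=\ZZ\oplus\colim_{V\supset W,\ O\supset A}\Hom\bigl(C_*(V,V\cap O),\,C_*(Y^h,*)\bigr).
\]
The augmentation and the evaluation of sections define a natural map $C_*(\Gamma_A)\to G$. It is a quasi-isomorphism on sets of at most one point. By (\ref{points}) and Proposition \ref{local}, we have $T_1C_*(X_A)\simeq T_1G$.

The functor $G$ has the Mayer--Vietoris property for subcomplexes. So $\cre_WG$ is acyclic whenever $W$ has at least two maximal simplices, and $T_1G\simeq G(N)$ by Proposition \ref{filtration}. Theorem \ref{converges} now shows that
\[
H_i(X_A(N))\longrightarrow H_i(G(N))=H_i(*)\oplus\widetilde H_{2n+i}(Y^h)
\]
is an isomorphism for all $i\leq 1$. As $X_A(N)$ is connected, $\widetilde H_{2n+i}(Y^h)=0$ for $i\leq 0$. The Hurewicz theorem completes the proof.
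\end{proof}

\begin{prop}\label{formal}
The homotopy fibre of $C_*(\Gamma_A(N))\to T_kC_*(\Gamma_A)$ is $(k+1)$-connective.
\end{prop}

\begin{proof}
Section spaces take unions of subcomplexes to homotopy fibre products, so Lemma \ref{cross} applies to $L=\Gamma_A$. A homotopy fibre of $p_i$ is the space of extensions over $\sigma_i$ of a section given over $\partial\sigma_i$. It is contractible if $\sigma_i\subset A$. Otherwise it is non-empty and connected, because $\dim\sigma_i\leq 2n$ and $Y^h$ is $2n$-connected. Now apply Lemma \ref{cross}(2) and Proposition \ref{filtration}, and pass to the colimit over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainham}]
The first assertion is Proposition \ref{conn}. For the second, consider the commutative square
\[
\begin{CD}
C_*(X_A(N)) @>>> T_kC_*(X_A)\\
@VVV @VVV\\
C_*(\Gamma_A(N)) @>>> T_kC_*(\Gamma_A).
\end{CD}
\]
The right map is a quasi-isomorphism, by (\ref{points}) and Proposition \ref{local}. The horizontal maps are homology isomorphisms in degrees at most $k$, by Theorem \ref{converges} and Proposition \ref{formal}. Since $k$ is arbitrary, the left map is a quasi-isomorphism. By excision, this says that
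\[
\colim_{O\supset A}X^h(M,O)\longrightarrow\colim_{O\supset A}\Gamma(M,O;E^h)
\]
is a homology isomorphism. Finally, pass to the colimit as $M\setminus A$ exhausts $M$.
\end{proof}

\section{The symplectic case}\label{symp}

Proposition \ref{soft} fails for symplectic connections, since a closed $1$-form defined near a compact set need not extend. We therefore compare $X^s_c(M)$ with $X^h_c(M)$ through a fibre sequence.

Let $\cA^1_c(M)$ and $\cZ^2_c(M)$ be the presheaves of compactly supported $1$-forms and closed $2$-forms on $B\times M$. Define $X'$ by the cartesian square
\begin{equation}\label{globalsquare}
\begin{CD}
X' @>>> \cA^1_c(M)\\
@VVV @VV{d}V\\
X^s_c(M) @>{\tau\mapsto\tau-\omega}>> \cZ^2_c(M).
\end{CD}
\end{equation}
Thus $X'(B)$ consists of the compactly supported $1$-forms $\eta$ with $(\omega+d\eta)^{n+1}=0$ whose restrictions $\beta_t$ to the fibres are closed.

\begin{lem}\label{retract}
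The inclusion $X^h_c(M)\to X'$ is a weak equivalence.
\end{lem}

\begin{proof}
Every $\eta\in X'(B)$ is admissible, because $d\beta_t=0$. So $R$ is a retraction of $X'$ onto $X^h_c(M)$. The vector field $v$ in the definition of $R(\eta)$ is independent of $s$ and symplectic on each fibre. Pull $\eta$ back to $[0,1]\times B\times M$, let $u$ be the new coordinate, and form $\eta^{uv}$. By (\ref{gauge}) this is an element of $X'([0,1]\times B)$. It is natural in $B$, and restricts to $\eta$ at $u=0$ and to $R(\eta)$ at $u=1$. Hence it defines a simplicial homotopy from the identity of $X'$ to $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\cA^1_c(M)$ is contractible, being a module over the contractible simplicial ring $\cA^0$. The homomorphism $d$ maps it onto the identity component of $\cZ^2_c(M)$, which consists of the forms with trivial class in $H^2_c(M;\RR)$. So $d$ is a Kan fibration, and (\ref{globalsquare}) is homotopy cartesian.

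Taking germs along graphs, and restricting forms to graphs, maps (\ref{globalsquare}) to the square of compactly supported sections of (\ref{localsquare}). We obtain a map of homotopy fibre sequences
\[
\begin{CD}
X' @>>> X^s_c(M) @>>> \cZ^2_c(M)\\
@VVV @VVV @VVV\\
\Gamma_c(M;E^h) @>>> \Gamma_c(M;E^s) @>>> \Map_c(M,\cZ^2).
\end{CD}
\]
The right map is a weak equivalence: on $\pi_i$ it is the de Rham isomorphism for $H^{2-i}_c(M;\RR)$. The left map restricts on $X^h_c(M)$ to the map of Theorem \ref{mainham}, so it is a homology isomorphism by Lemma \ref{retract}. In particular $\Gamma_c(M;E^h)$ is connected. Hence the part of $\Gamma_c(M;E^s)$ lying over the base point component of $\Map_c(M,\cZ^2)$ is a single path component. Comparing Serre spectral sequences, we see that $X^s_c(M)$ maps to this component by a homology isomorphism.
\end{proof}

\section{Connection to Haefliger's classifying space}\label{haefliger}

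Vanishing results for the low homotopy groups of $\BG$ go back to Haefliger \cite{Haefliger} and McDuff \cite{McDuff87}. We can now compute the first non-zero group above degree two, together with its $k$-invariant.

We use the following theorem of Banyaga \cite[\S II.6]{Banyaga}: the Calabi homomorphism, which sends the isotopy generated by $H$ to $\int H\,\omega^n\,dt$, maps the universal cover of $\Ham_c(\RR^{2n})$ onto $\RR$ with perfect kernel. That universal cover is the fundamental group of $X^h_c(\RR^{2n})$. So the Calabi homomorphism identifies $H_1(X^h_c(\RR^{2n}))$ with $\RR$.

\begin{thm}
Let $Q$ be the homotopy fibre of the $(n+1)$st power map $K(\RR,2)\to K(\RR,2n+2)$. The transverse symplectic class lifts to a $(2n+2)$-connected map $\BG\to Q$. In particular,
\[
\pi_2(\BG)\cong\RR\cong\pi_{2n+1}(\BG),
\]
and the other homotopy groups in degrees at most $2n+1$ vanish.
\end{thm}

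\begin{proof}
Define $c\colon Y^h\to\cZ^{2n+1}$ by $c(\eta)=a\wedge(da)^n$, where $a=\eta|_{B\times 0}$. This form is closed because $(\omega+d\eta)^{n+1}=0$. We claim that $c$ induces an isomorphism on $\pi_{2n+1}$.

Take $M=\RR^{2n}$ and write $\omega=d\lambda$. The map $c$ extends to $E^h$ if we let $a$ be the restriction of $\lambda+\eta$ to the graph. The extension vanishes on the zero section, since $\lambda\wedge\omega^n=0$. By Theorem \ref{mainham},
\[
H_1(X^h_c(M))\cong H_1(\Omega^{2n}Y^h)\cong\pi_{2n+1}(Y^h).
\]
Under this isomorphism, the value of $c$ on the class of the edge $\eta=-H\,dt$ is, up to a universal sign,
\[
\int_{[0,1]\times M}(\lambda+\eta)\wedge(\omega+d\eta)^n=-(n+1)\int_{[0,1]\times M}H\,\omega^n\wedge dt,
\]
where we have integrated by parts. The claim follows from Banyaga's theorem. Since $Y^h$ is $2n$-connected and $\cZ^{2n+1}$ is a $K(\RR,2n+1)$, the map $c$ is $(2n+2)$-connected.

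A model for $Q$ is the presheaf of pairs $(w,\gamma)\in\cZ^2\times\cA^{2n+1}$ with $d\gamma=w^{n+1}$. Define a map $Y^s\to Q$ over $\cZ^2$ by $\tau\mapsto(\tau|_{B\times 0},0)$. Its pullback along $d\colon\cA^1\to\cZ^2$ is a map from $Y^h$ to the presheaf of pairs $(a,\gamma)$ with $d\gamma=(da)^{n+1}$. That presheaf is weakly equivalent to $\cZ^{2n+1}$ via $(a,\gamma)\mapsto a\wedge(da)^n-\gamma$. So the induced map of homotopy fibres over $\cZ^2$ is $c$, and the theorem follows.
\end{proof}

\begin{cor}
Let $P$ be a CW complex of dimension at most $2n+2$. A class $u\in H^2(P;\RR)$ is induced by a map $P\to\BG$ if and only if $u^{n+1}=0$. \qed
\end{cor}

\section{Relation to discrete groups and flat bundles}\label{groups}

By Remark \ref{models} there is a homotopy fibre sequence
\begin{equation}\label{fibseq}
X^s_c(M)\longrightarrow B\Symp_c(M)^\delta\longrightarrow B\cG,
\end{equation}
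natural for symplectic embeddings of codimension zero.

\begin{cor}
Let $U\subset\RR^{2n}$ be open and star-shaped about the origin. Then the inclusion $\Symp_c(U)^\delta\to\Symp_c(\RR^{2n})^\delta$ induces an isomorphism on integral group homology.
\end{cor}

\begin{proof}
The set $U$ is homeomorphic to $\RR^{2n}$, and the collapse map between the one-point compactifications has degree one. So $\Gamma_c(U;E^s)\to\Gamma_c(\RR^{2n};E^s)$ is a weak equivalence. By Theorem \ref{main}, the map of fibres in (\ref{fibseq}) is a homology isomorphism.

Conjugation by contracting dilations deforms any compact family of symplectomorphisms to one supported in $U$, and it preserves the property of being supported in $U$. So the map of base spaces is a weak equivalence, and the Serre spectral sequence gives the result.
\end{proof}

\begin{expl}
Gromov \cite{Gromov} proved that $\Symp_c(\RR^4)$ is contractible. Hence, for every star-shaped open set $U\subset\RR^4$, the discrete group $\Symp_c(U)^\delta$ has the homology of $\Omega^4B\overline{\Gamma}{}^{\omega}_4$.
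\end{expl}

\subsection{Closed manifolds}
Let $\nu$ be a symplectic vector bundle of rank $2n$ over a manifold $L$. Let $E^s(\nu)(B)$ be the set of pairs consisting of a map $x\colon B\to L$ and a germ, along the zero section of $x^*\nu$, of a flat symplectic connection. This defines a bundle over $\Sing L$ with fibre $Y^s$. We call its sections \emph{symplectic Haefliger structures with normal bundle $\nu$}. Restricting $\tau$ to the zero section assigns to each of them a class in $H^2(L;\RR)$.

A smooth family of Darboux charts identifies $E^s$ with $E^s(TM)$, and the trivial connection has class $[\omega]$. The map $E^s(TM)\to\Sing M\times\cZ^2$ has homotopy fibre $Y^h$, which is $2n$-connected. So two sections are homotopic if and only if they have the same class. For closed $M$, Theorem \ref{main} therefore takes the following form.

\begin{cor}\label{closed}
If $M$ is closed, then $\oB\Symp(M)$ has the homology of the space of symplectic Haefliger structures on $M$ with normal bundle $TM$ and class $[\omega]$.

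In particular, let $f\colon M\to M'$ be a homotopy equivalence of closed symplectic manifolds such that $f^*[\omega']=[\omega]$ and $f^*TM'\cong TM$ as symplectic vector bundles. Then $\oB\Symp(M)$ and $\oB\Symp(M')$ have isomorphic homology. \qed
\end{cor}

Let $L\to P$ be a smooth bundle with closed fibre $M$ and structure group $\Symp(M)$, and let $\nu$ be its vertical tangent bundle. Call the bundle \emph{formally flat} if $L$ has a symplectic Haefliger structure with normal bundle $\nu$ whose class restricts to the symplectic class on every fibre. Every flat bundle is formally flat, and the converse holds up to bordism.

\begin{cor}
Suppose that $L\to P$ is formally flat and that $P$ is closed and oriented. Then there is a map $f\colon P'\to P$ of closed oriented manifolds, bordant to the identity of $P$, such that $f^*L$ admits a flat symplectic connection.
\end{cor}

\begin{proof}
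Let $X(L/P)$ be the presheaf of pairs consisting of a map $B\to P$ and a flat symplectic connection on the pullback of $L$. It is a bundle over $\Sing P$ with fibre $X^s(M)$, and it is the homotopy pullback of $B\Symp(M)^\delta\to B\cG$ along the classifying map of $L$.

Taking germs defines a map $X(L/P)\times_{\Sing P}\Sing L\to E^s(\nu)$ over $\Sing L$. Its adjoint is a map $X(L/P)\to\Gamma(L/P)$ over $P$, where the fibre of $\Gamma(L/P)$ at a point $p$ is the space of Haefliger structures which Corollary \ref{closed} associates with the fibre $L_p$. This map is a homology isomorphism on fibres. It is therefore a homology isomorphism, and hence an isomorphism on oriented bordism.

Formal flatness provides a section $P\to\Gamma(L/P)$. Lift its bordism class to a map $P'\to X(L/P)$, and let $f$ be the composite with the projection to $P$.
\end{proof}

\begin{expl}
By Moser's theorem, a smooth family of cohomologous symplectic forms on $M$, parametrised by a connected closed oriented manifold $P$, makes $P\times M$ into a symplectic bundle. Suppose that the family is homotopic to a constant one through families of non-degenerate $2$-forms. Then $\nu$ is pulled back from $M$, and pulling back the Haefliger structure of $M$ shows that the bundle is formally flat. So it is bordant to a flat bundle, whether or not the family is null-homotopic through symplectic forms.
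\end{expl}

\appendix

\section{Subdivision and stalks}

Let $D$ be a presheaf of abelian groups on polytopes. For $z\in D(B)$, pulling back $z$ along affine simplices defines a chain map from the complex of affine singular chains of $B$ to $D(\Delta^\bullet)$. The usual universal formulas of singular homology therefore apply to $D(\Delta^\bullet)$.

\begin{lem}\label{subdivision}
\leavevmode
\begin{enumerate}
\item Barycentric subdivision is a chain map $D(\Delta^\bullet)\to D(\Delta^\bullet)$ which is homotopic to the identity.
\item The two restriction maps $D([0,1]\times\Delta^\bullet)\to D(\Delta^\bullet)$ are chain homotopic.
\item Let $\Phi\to\Phi'$ be a map of bounded complexes of presheaves which is a quasi-isomorphism on all stalks. Then $\Phi(\Delta^\bullet)\to\Phi'(\Delta^\bullet)$ induces a quasi-isomorphism of total complexes.
\end{enumerate}
\end{lem}

\begin{proof}
The standard subdivision operator, its homotopy to the identity and the prism operator are given by affine chains in $\Delta^p$ and in $[0,1]\times\Delta^p$. This proves (1) and (2).

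Suppose that all stalks of $D$ vanish. Then every element of $D(\Delta^p)$ restricts to zero near each point of $\Delta^p$. By the Lebesgue number lemma, some iterated barycentric subdivision of it is zero. So $D(\Delta^\bullet)$ is acyclic by (1). To prove (3), apply this to the homology presheaves of the cone of $\Phi\to\Phi'$ and use the spectral sequence of the double complex.
\end{proof}

\end{document}
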